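# Finiteness of exponential Gauss–Manin connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne's finiteness theorem for monodromy will be extended to irregular connections. On a fixed smooth complex quasi-projective variety, the exponential Gauss–Manin connections of bounded rank, with prescribed exponents at infinity, have only finitely many irreducible constituents. The main step is a rigidity property of critical values, which holds without any Hodge theory.

## 1. Introduction

### 1.1.

Deligne [De87] proved that the smooth projective families over a fixed complex variety give rise to only finitely many Gauss–Manin connections of each rank. These connections have regular singularities. He later proved a counterpart for $\ell$-adic sheaves over finite fields, in which wild ramification is allowed provided it is bounded [EK12].

Over $\mathbb C$ the analogue of wild ramification is irregularity. The irregular connections of geometric origin are those satisfied by exponential integrals $\int e^f\omega$. Examples are the Airy, Bessel and Kloosterman connections and the connections of Landau–Ginzburg models. It is natural to ask whether they too obey a finiteness theorem. This article shows that they do, in every dimension.

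### 1.2.

Let $X$ be a smooth connected complex quasi-projective variety. Fix a smooth projective compactification $\overline X$ whose boundary is a divisor $D=\bigcup D_a$. Write $E^f=(\mathcal O,d+df)$.

At the generic point of $D_a$ any connection on $X$ splits formally, after a finite extension, as $\bigoplus E^q\otimes R_q$ with each $R_q$ regular. The $q$ are Puiseux series taken modulo series without pole, and will be called the *exponents*. Let $\Theta=(\Theta_a)$ be a choice of a finite set of such polar parts for each $a$.

Suppose $p:Y\to X$ is a morphism from a smooth variety and $f\in\mathcal O(Y)$. A connection on $X$ that agrees with some $H^ip_+E^f$ on a dense open subset is an *exponential Gauss–Manin connection*.

More generally, a regular holonomic module $N$ on $X\times\mathbb A^1_t$ determines, over a dense open subset of $X$, a connection
$$M(N)=\mathrm{pr}_+(N\otimes E^t).$$
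Such a connection is *of Hodge origin* if the constituents of $N$ come from polarisable integral variations of Hodge structure (Definition 3.3). This class contains the exponential Gauss–Manin connections, and all their subquotients cut out by rational perverse sheaves on $X\times\mathbb A^1$.

**Theorem 1.1 (Finiteness).** *Fix $X$, $\Theta$ and an integer $n$. Up to isomorphism and semisimplification, there are only finitely many connections on $X$ of Hodge origin that have rank at most $n$ and exponents in $\Theta$.*

Taking $N$ supported on $t=0$ gives back Deligne's theorem, which is used in the proof.

The singular locus $\Sigma(N)$ of $N$ over the generic point of $X$ plays the role of the set of critical values of $f$. It satisfies the following, with no integrality or Hodge hypothesis.

**Theorem 1.2 (Rigidity).** *Let $X$ be a curve and fix $\Theta,n$. Consider all $N$ such that $M(N)$ extends to an irreducible connection on $X$ of rank at most $n$ with exponents in $\Theta$. Up to translation in $t$, the curves $\Sigma(N)$ form a finite set.*

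### 1.3. Outline of the argument

One would like to apply Deligne's theorem on the complement of $\Sigma(N)$. However $\Theta$ only prescribes the polar parts of the branches of $\Sigma(N)$. This locus can therefore move, whereas Deligne's theorem needs a fixed variety. On a curve the difficulty is overcome as follows.

1) The possible curves $\Sigma(N)$ lie in finitely many equisingular families.

2) Moving $\Sigma(N)$ in such a family, and transporting $N$ topologically, changes none of the connections $\mathrm{pr}_+(N\otimes E^{\tau t})$. The transport need not preserve Hodge structures, so this alone is not enough.

3) There is a connection $\mathcal B$ on $X\times\mathbb G_m$ that depends only on the connections in 2) and contains all their constituents. It is again a Laplace transform.

4) The Hodge structure on $\mathcal B$ is read off before the move, and its singular locus after the move. The singular locus thus lies in one fixed curve, and Deligne's theorem applies.

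### 1.4. Related work

The closest irregular result known to me is due to Sabbah [Sab22]. He proves finiteness for *rigid* irreducible connections on an open subset of $\mathbb P^1$, given the rank, the exponents and the order of quasi-unipotence. Theorem 1.1 needs no rigidity and holds over any base. I am not aware of an earlier result of this kind for non-rigid irregular connections.

Deligne asked whether his theorem holds uniformly in families [De87, Question 3.13]. Engel and Tayou [ET23] proved this for $\mathbb Q$-anisotropic monodromy. No uniformity of this kind is used here.

Encoding exponential cohomology by sheaves on $\mathbb A^1$ follows Kontsevich–Soibelman [KS11] and Fresán–Jossen [FJ]. The formal structure of $M(N)$ was computed by Roucairol [Ro07]. Step 2) is an instance of irregular isomonodromy [JMU81], proved here with Malgrange's canonical lattice [Ma96]. The connection $\mathcal B$ is a version of the path algebra construction familiar from Hain–Zucker [HZ87].

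### 1.5. The hypotheses

The rank in Theorem 1.1 is that of the rational object. It is not enough to bound the rank of a complex constituent (§3.3).

Semisimplification is needed already in the regular case, as the extensions defined by $\log x+\lambda\log(x-1)$, $\lambda\in\mathbb Q$, show.

The connections $E^{\lambda x}$ on $\mathbb A^1$ show that a bound on pole orders cannot replace $\Theta$. One could ask for finiteness up to isomonodromy as $\Theta$ moves, but that question is not treated here.

### 1.6. Plan of the article

The connection $\mathcal B$ is constructed in §2, and Laplace transforms are set up in §3. The critical curves are classified in §4 and moved in §5. The theorems are proved in §6. Appendix A states the published results that are used.

## 2. Path connections

### 2.1. Conventions

A *connection* is an algebraic vector bundle with an integrable connection, on a smooth connected variety. Its *constituents* are its irreducible subquotients.

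Injectivity and surjectivity of a horizontal map can be tested on one fibre. A subconnection defined on a dense open subset extends uniquely, and hence so does a subquotient. "Very general" means outside a countable union of proper closed subvarieties.

### 2.2. Generated subconnections

The subconnection *generated* by a vector in a fibre is the smallest subconnection containing that vector.

**Lemma 2.1.** *Let $Y\to T$ be a smooth morphism of smooth connected varieties, with connected fibres and a section $y_0$. Let $\mathcal E$ be a connection on $Y$, let $b$ be a horizontal section of $y_0^*\mathcal E$, and let $\mathcal C\subset\mathcal E$ be generated by any value of $b$. For very general $\tau\in T$, the restriction $\mathcal C_\tau$ to $Y_\tau$ is generated by $b(\tau)$.*

*Proof.* Choose a countable algebraically closed field $k$ of definition for the data. Let $\tau$ be generic over $k$, so that it embeds $k(T)$ in $\mathbb C$.

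The subconnection of $\mathcal E_\tau$ generated by $b(\tau)$ is invariant under $\mathrm{Aut}(\mathbb C/k(T))$, so it is defined over $k(T)$. It thus spreads out to a subbundle $\mathcal G\subset\mathcal E$, defined over $k$, above a dense open $T'\subset T$. We may assume that $\mathcal G$ contains $b$ and is stable under vertical vector fields.

Let $\xi$ be a local vector field on $T'$ defined over $k$, and let $\tilde\xi$ be a local lift. The map
$$\mathcal G\to\mathcal E/\mathcal G,\qquad v\mapsto\nabla_{\tilde\xi}v$$
is $\mathcal O$-linear and independent of the lift. It is horizontal along the fibres, because the bracket of $\tilde\xi$ with a vertical field is vertical. Taking $\tilde\xi$ tangent to the section shows that it kills $b$.

On $Y_\tau$ its kernel is therefore a subconnection containing $b(\tau)$, so it is all of $\mathcal G_\tau$. Since $\tau$ is generic, the map vanishes identically. Hence $\mathcal G$ extends to a subconnection of $\mathcal E$ containing $b$, and $\mathcal C_\tau\subset\mathcal G_\tau$. The reverse inclusion is clear. ∎

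### 2.3. The path connection

Fix $x_0\in X$. Let $\mathcal N$ be a connection on $X\times T$, where $T$ is a point or $\mathbb G_m$. Put
$$\mathcal W=\mathcal N|_{x_0\times T},\qquad \mathcal A(\mathcal N)=\mathrm{Hom}(\mathrm{pr}_T^*\mathcal W,\mathcal N).$$
The identity is a horizontal section of $\mathcal A(\mathcal N)$ along $x_0\times T$. The subconnection $\mathcal B(\mathcal N)$ that it generates will be called the *path connection*.

**Lemma 2.2.**

1) *For every $\tau$, each constituent of $\mathcal N_\tau$ is a constituent of $\mathcal B(\mathcal N)_\tau$.*

2) *If some $\mathcal N_\tau$ is irreducible then $\mathcal B(\mathcal N)=\mathcal A(\mathcal N)$.*

3) *Let $T$ be a point. A subspace $V\subset\mathcal N_{x_0}$ is the fibre of a subconnection if and only if it is stable under $\mathcal B(\mathcal N)_{x_0}\subset\mathrm{End}(\mathcal N_{x_0})$.*

*Proof.* 1) The evaluation map $\mathcal B(\mathcal N)_\tau\otimes\mathcal W_\tau\to\mathcal N_\tau$ is horizontal, and it is onto at $x_0$.

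2) The subconnections of $\mathcal N_\tau\otimes\mathcal W_\tau^\vee$ are the $\mathcal N_\tau\otimes V$ with $V\subset\mathcal W_\tau^\vee$. Only the largest of them contains the identity.

3) Suppose $V=\mathcal G_{x_0}$. The maps sending $V$ into $\mathcal G$ form a subconnection containing the identity, hence containing $\mathcal B(\mathcal N)$. Conversely, if $V$ is stable, then the image of $\mathcal B(\mathcal N)\otimes V\to\mathcal N$ has fibre $V$. ∎

The point of the construction is that it depends only on the individual fibres $\mathcal N_\tau$.

**Proposition 2.3.** *Let $\mathcal N,\mathcal N'$ be connections on $X\times\mathbb G_m$ with $\mathcal N_\tau\cong\mathcal N'_\tau$ for every $\tau$. Then $\mathcal B(\mathcal N)\cong\mathcal B(\mathcal N')$ as connections on $X\times\mathbb G_m$.*

*Proof.* Let $\mathcal C\subset\mathcal A(\mathcal N)\oplus\mathcal A(\mathcal N')$ be generated by $(\mathrm{id},\mathrm{id})$. Its two projections have images $\mathcal B(\mathcal N)$ and $\mathcal B(\mathcal N')$.

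Take $\tau$ very general and choose an isomorphism $\phi:\mathcal N_\tau\to\mathcal N'_\tau$. The map $h\mapsto\phi h\phi_{x_0}^{-1}$ is an isomorphism $\mathcal A(\mathcal N)_\tau\to\mathcal A(\mathcal N')_\tau$ that takes the identity to the identity. By Lemma 2.1 its graph contains $\mathcal C_\tau$. So both projections of $\mathcal C$ are injective. ∎

## 3. Laplace transforms

### 3.1. Critical loci

In this article a *module* is a regular holonomic $\mathcal D$-module $N$ on $X'\times\mathbb A^1$, for some dense open $X'\subset X$. It will be identified with its perverse sheaf. It is *constant* if it is pulled back from $X'$.

Let $\Sigma\subset X'\times\mathbb A^1$ be closed, and finite étale over $X'$. The module $N$ is *adapted* to $\Sigma$ if the cohomology sheaves of its perverse sheaf are locally constant on $\Sigma$ and on its complement. After shrinking $X'$ every module is adapted to some $\Sigma$. The smallest choice is the *critical locus* $\Sigma(N)$.

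An adapted module has a *Laplace transform*
$$\mathcal L(N)=\mathrm{pr}_+(N\otimes E^{\tau t}),$$
which is a connection on $X'\times\mathbb G_m$, and $M(N)=\mathcal L(N)_1$. Its standard properties (L1)–(L3) are listed in §A.1.

**Lemma 3.1.** *Suppose $N$ is adapted and has no nonzero constant submodule. Then no fibre $N_x$ has a nonzero constant submodule, and the generic rank of $N$ is at most the rank of $M(N)$.*

*Proof.* The maximal constant submodules of the fibres fit together into a constant submodule of $N$, so they vanish. Thus the perverse sheaf $N_x$ has cohomology on $\mathbb A^1$ only in degree $0$, and its Euler characteristic is nonnegative. This Euler characteristic is the total dimension of the vanishing cycles minus the generic rank. By (L1) the first term is the rank of $M(N)$. ∎

### 3.2. Hodge origin

A perverse sheaf of $\mathbb Q$-vector spaces is *of Hodge type* if each of its simple constituents is the intersection complex of a direct factor of a polarisable integral variation of Hodge structure, on some smooth locally closed subvariety.

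**Lemma 3.2.** *This class is stable under subquotients. It is also stable under taking the perverse cohomology of direct images, inverse images, external products and duals.*

*Proof.* The first claim is clear. For the second, long exact sequences reduce us to intersection complexes of polarisable integral variations. Such a complex underlies a mixed Hodge module, and it comes from a constructible complex of $\mathbb Z$-modules. The operations preserve both properties, by (H4).

A simple constituent of the result is therefore a summand of a pure Hodge module, and its local system $V$ has an invariant lattice. Generically $V$ is a factor of a polarisable rational variation. By (H2) the $V$-isotypic part is a subvariation, and it has a lattice. ∎

For a rational perverse sheaf $P$ write $M(P)=M(P\otimes\mathbb C)$.

**Definition 3.3.** A connection on $X$ is *of Laplace type* if it agrees with some $M(N)$ on a dense open subset. It is *of Hodge origin* if one can take $N=P\otimes\mathbb C$ with $P$ of Hodge type.

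By the projection formula and (L1), generically $H^ip_+E^f=M(H^i(p,f)_+\mathcal O_Y)$. So exponential Gauss–Manin connections are of Hodge origin, by Lemma 3.2.

### 3.3. An example

Let $X=\mathbb G_m$, with $\Theta_0=\{0\}$ and $\Theta_\infty=\{0,x,-x\}$. On $Y=X\times\mathbb G_m$ take $f=x(y^m+y^{-m})/2$. The resulting connection has rank $2m$ and critical curve $t^2=x^2$. It is the sum of the Bessel connections of orders $\nu\in\frac1m\mathbb Z/\mathbb Z$. As $m$ grows, infinitely many irreducible connections of rank two appear, all with exponents in $\Theta$.

The same $\Theta$ is compatible with every curve
$$(t-c)^2=x^2+\alpha x+\beta.$$
This is the freedom that has to be controlled.

## 4. Critical curves

From here until §6.3, $X$ is a curve. Removing a point if necessary, assume that $X$ is affine. Enlarge each $\Theta_a$ so that it is Galois stable and contains $0$.

For a monic separable $F\in\mathcal O(X)[t]$, let $\Sigma_F$ be its zero locus. Let $X_F\subset X$ be the open set where its discriminant is nonzero. A module is *adapted to $F$* if it is defined on $X_F\times\mathbb A^1$ and adapted to $\Sigma_F$ there.

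### 4.1. Removing singular fibres

**Lemma 4.1.** *Suppose $\Sigma(N)\subset\Sigma_F$ and $M(N)$ extends to a connection on $X$.*

1) *The transform $\mathcal L(N)$ extends to a connection on $X\times\mathbb G_m$.*

2) *If $N$ has no nonzero constant submodule, then it agrees generically with a module adapted to $F$. Any rational structure on $N$ extends too.*

*Proof.* Shrink $X'$ so that $X'\subset X_F$ and $N$ is adapted. Let $c\in X\setminus X'$.

1) The roots of $F$ are bounded near $c$. By §A.2 every $\mathcal L(N)_\tau$ is regular at $c$, so $\mathcal L(N)$ is regular along $c\times\mathbb G_m$. Its monodromy around this divisor is trivial, since it is trivial for $\tau=1$. Hence it extends.

2) Suppose $c\in X_F$. Over a small disc around $c$ the pair formed by $X\times\mathbb A^1$ and $\Sigma_F$ is topologically a product. Over the punctured disc, $N$ therefore amounts to a fibre $N_x$ together with a monodromy automorphism $\mu$. This pair is the nearby cycle object of $N$ along $c$, and it suffices to show that $\mu=1$.

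Nearby cycles are computed by the $V$-filtration along $c$ (§A.4). This filtration is unchanged by the Fourier transform in $t$, which only renames the operators $t$ and $\partial_t$. By 1), the Fourier transform of $\mu-1$ vanishes where $\tau\ne0$. So the image of $\mu-1$ is a constant submodule of $N_x$, and it is zero by Lemma 3.1. ∎

### 4.2. The space of critical curves

Let $\mathcal S$ be the set of monic separable $F\in\mathcal O(X)[t]$ of degree at most $n$ such that, at each $a\in D$, every Puiseux root of $F$ has its polar part in $\Theta_a$.

**Lemma 4.2.** *The set $\mathcal S$ is a constructible subset of a finite-dimensional vector space. If $M(N)$ extends to a connection on $X$ of rank at most $n$ with exponents in $\Theta$, then $\Sigma(N)$ is cut out by some $F\in\mathcal S$.*

*Proof.* The coefficients of any $F\in\mathcal S$ have poles of bounded order. The number of roots with a given polar part $q$ is read from the Newton polygon of $F(t+q)$. It depends only on which of finitely many Laurent coefficients vanish. This gives the first claim.

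For the second, $\Sigma(N)$ has degree at most $n$ by (L1). By §A.2 its branches are bounded near each point of $X$, and their polar parts at $a\in D$ lie in $\Theta_a$. ∎

By Noetherian induction, partition $\mathcal S$ into finitely many smooth connected locally closed *strata* $\mathcal S_j$ such that:

- the degree of $F$ and the cardinality of $X\setminus X_F$ are constant on $\mathcal S_j$;
- there is a point $x_j$ lying in $X_F$ for all $F\in\mathcal S_j$.

The discriminants are sections of one line bundle $\mathcal O(mD)$, and for $m$ large they all vanish on $D$. On a stratum their zero sets have constant cardinality. So the points of $X\setminus X_F$ move holomorphically with $F$, and meet neither each other nor $D$.

## 5. Moving the critical curve

**Proposition 5.1.** *Let $F,F'$ lie in the same stratum. Suppose $N$ is adapted to $F$ and $M(N)$ extends to $X$. Then there is a module $N'$ adapted to $F'$ such that, for every $\tau\ne0$, the connections $\mathcal L(N)_\tau$ and $\mathcal L(N')_\tau$ extend to isomorphic connections on $X$.*

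*Proof.* Any two points of a stratum are joined by a chain of holomorphic discs. So we may assume that $F$ and $F'$ belong to a holomorphic family $F_s$ over a disc $S$.

**Transport of the module.** Let $c_k(s)$ be the points of $X\setminus X_{F_s}$. Let $Z\subset\overline X\times S$ be the complement of the smooth divisor
$$H=(D\times S)\cup\bigcup_kc_k(S).$$
The curves $\Sigma_{F_s}$ form a hypersurface $\Sigma\subset Z\times\mathbb A^1$, which is a finite unramified cover of $Z$.

The pair $(Z\times\mathbb A^1,\Sigma)$ is a fibre bundle over $Z$, and $Z$ is a fibre bundle over $S$. So the pair is topologically trivial over $S$. The perverse sheaf of $N$ therefore extends to a perverse sheaf on $Z\times\mathbb A^1$, constructible with respect to $\Sigma$. Its slices give modules $N_s$ adapted to $F_s$. Let $N'$ be the one at $F'$.

**The family of connections.** The closure of $\Sigma$ in $\overline X\times\mathbb P^1\times S$ is analytic. So the direct image of the perverse sheaf to this manifold is constructible. It corresponds to a regular holonomic module $\mathscr N$, localised along the complement of $Z\times\mathbb A^1$.

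Fix $\tau\neq0$ and take the proper direct image
$$\mathscr M=\mathrm{pr}_+(\mathscr N\otimes E^{\tau t})$$
on $\overline X\times S$. Over $Z$, the characteristic variety of $\mathscr N\otimes E^{\tau t}$ lies in the union of the zero section and the conormal bundles of $\Sigma$ and $Z\times\infty$. Both of these hypersurfaces are unramified over $Z$, so $\mathscr M$ is smooth on $Z$.

Being holonomic and localised along $H$, it is a flat meromorphic connection with poles on $H$. By base change its slice at $s$ is the meromorphic extension of $\mathcal L(N_s)_\tau$.

**The lattice.** Let $\Lambda\subset\mathscr M$ be the canonical lattice of §A.3. It is a holomorphic vector bundle on $\overline X\times S$. We claim that $\nabla_{\partial_s}$ preserves $\Lambda$. By Hartogs' theorem this can be checked away from a discrete subset of $H$, and there $\mathscr M$ has a formal decomposition $\bigoplus E^{q_i}\otimes R_i$.

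First consider a component $a\times S$ with $a\in D$. The polar parts $q_i(\cdot,s)$ are exponents of $\mathcal L(N_s)_\tau$. By §A.2 they lie in the finite set $\tau\Theta_a$, so they are independent of $s$. Also $\partial_s$ is tangent to $a\times S$, so it preserves the Deligne lattices of the $R_i$. Hence $\nabla_{\partial_s}$ preserves $\Lambda$ along $a\times S$.

Next consider a component $c_k(S)$. Here all $q_i$ vanish, again by §A.2. The local monodromy is trivial, because it is trivial on the slice belonging to $N$, by Lemma 4.1(1). The residue on $\Lambda$ is therefore zero, and $\nabla$ has no pole along $c_k(S)$. This proves the claim. It also shows that each $\mathcal L(N_s)_\tau$ extends to $X$.

Parallel transport along $\partial_s$ now gives holomorphic isomorphisms between the bundles $\Lambda|_{\overline X\times s}$. They are horizontal by flatness, and algebraic by GAGA. ∎

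## 6. Proofs of the theorems

### 6.1. A single critical curve

Choose one polynomial $F_j$ in each stratum $\mathcal S_j$. Consider the algebraic functions $u-v$, where $u$ is a root of $F_j$ and $v\in\mathbb C$ is a root of $F_j(x_j,t)$, for all $j$. They form a finite Galois-stable set and are integral over $\mathcal O(X)$. Let $G\in\mathcal O(X)[t]$ be the monic separable polynomial having them as roots. It depends only on $X,n,\Theta$ and the choices just made.

**Theorem 6.1.** *Let $M$ be a connection of Laplace type on $X$, of rank at most $n$, with exponents in $\Theta$. Every constituent of $M$ is generically a constituent of some $M(Q)$, where $Q$ is a simple nonconstant module adapted to $G$ and $\operatorname{rk}M(Q)\le n^2$.*

*If $M$ is of Hodge origin, one may take $Q$ to be a summand of $R\otimes\mathbb C$, where $R$ is a simple nonconstant perverse sheaf of Hodge type, adapted to $G$, with $\operatorname{rk}M(R)\le n^2$.*

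*Proof.* Write $M=M(N)$. By (L2) and §2.1 we may assume that $N$ is simple and nonconstant. In the Hodge case we assume instead that $N=P\otimes\mathbb C$, with $P$ simple, nonconstant and of Hodge type. In both cases $N$ has no nonzero constant submodule.

By Lemmas 4.2 and 4.1, $N$ is adapted to some $F\in\mathcal S$. Let $\mathcal S_j$ be the stratum of $F$ and take $x_0=x_j$ as basepoint. Proposition 5.1 gives a module $N'$ adapted to $F_j$. By Lemma 4.1, both $\mathcal N=\mathcal L(N)$ and $\mathcal N'=\mathcal L(N')$ extend to $X\times\mathbb G_m$. Their fibres are isomorphic, so Proposition 2.3 gives
$$\mathcal B(\mathcal N)\cong\mathcal B(\mathcal N')\subset\mathcal A(\mathcal N').\tag{6.1}$$

Let $x\in X$ be general. By (L1), the exponents at $\tau=\infty$ of $\mathcal A(\mathcal N')|_{x\times\mathbb G_m}$ have the form $(u(x)-v)\tau$, with $u,v$ as in the definition of $G$. By (6.1) the same holds for each constituent $\mathcal Q$ of $\mathcal B(\mathcal N)$.

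On the other hand $\mathcal Q$ is a constituent of $\mathcal A(\mathcal N)$. By (L3), over a dense open subset of $X$,
$$\mathcal A(\mathcal N)=\mathcal L(K),\qquad K=H^0\delta_+(N\boxtimes\mathbb DN_{x_0}),$$
where $\delta(x,t,t')=(x,t-t')$. By (L2), $\mathcal Q=\mathcal L(Q)$ for a simple nonconstant constituent $Q$ of $K$.

Comparing exponents by (L1) gives $\Sigma(Q)\subset\Sigma_G$. The connection $M(Q)=\mathcal Q_1$ is defined on all of $X$ and has rank at most $n^2$. By Lemma 4.1(2), $Q$ may be taken to be adapted to $G$. By Lemma 2.2(1), each constituent of $M$ occurs in one of the $\mathcal Q_1$.

In the Hodge case, Lemma 3.2 shows that $K$ is the complexification of a perverse sheaf of Hodge type. So $Q$ is a summand of $R\otimes\mathbb C$ for a simple constituent $R$ of that sheaf.

The summands of $R\otimes\mathbb C$ are conjugates of $Q$ under automorphisms of the coefficient field. They are therefore nonconstant, and they all have critical locus $\Sigma(Q)$. Moreover $M(R)$ is generically a subquotient of $\mathcal A(\mathcal N)_1$, so it extends to $X$ and has rank at most $n^2$. Lemma 4.1(2) now applies to $R$. ∎

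In the example of §3.3, let $N$ be the sum of the structure sheaves of the lines $t=x+\gamma$ and $t=-x$. Its critical curve moves with $\gamma$, but
$$\mathcal B(\mathcal N)=E^{\tau(x-x_0)}\oplus E^{-\tau(x-x_0)}$$
does not. This also shows that Theorem 1.2 needs irreducibility.

### 6.2. Rigidity

*Proof of Theorem 1.2.* Since $M(N)$ is irreducible, $N$ has exactly one nonconstant simple constituent, and it has the same critical curve as $N$. So assume that $N$ is simple.

In the proof above, Lemma 2.2(2) now gives $\mathcal B(\mathcal N)=\mathcal A(\mathcal N)$. Choose $v\in\Sigma(N)_{x_0}$. Then (6.1) and (L1) show that the translate $\Sigma(N)-v$ lies in $\Sigma_G$. It is thus a union of irreducible components of this fixed curve. ∎

### 6.3. Finiteness on curves

Since ranks are bounded, Theorem 1.1 amounts to the finiteness of the set of constituents. It therefore suffices to show that only finitely many $R$ occur in Theorem 6.1.

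Such an $R$ is the intersection complex of an irreducible rational local system $V$ on one of finitely many fixed smooth varieties $U$. These are the complement of $\Sigma_G$ in $X_G\times\mathbb A^1$, and the connected components of $\Sigma_G$ over $X_G$. The rank of $V$ is at most $n^2$, by Lemma 3.1 in the first case and by (L1) in the second.

On a dense open subset of $U$, the local system $V$ is a direct factor of a polarisable integral variation. By (H2) this variation may be taken to be $V$-isotypic. Its local system then extends to $U$, so the variation itself extends, by (H3).

Deligne's theorem (H1) leaves finitely many possibilities for $V$, and hence for $R$. This proves Theorem 1.1 for curves. ∎

### 6.4. Higher dimensions

Now let $e=\dim X\ge2$, and fix $x_0\in X$. Embed $\overline X$ in projective space by the square of a very ample line bundle.

Consider the linear subspaces of codimension $e-1$ through $x_0$ that cut out a smooth connected curve meeting $D$ transversally at smooth points. By Bertini's theorem they form a dense open subset $T$ of a Grassmannian. The intersections of these curves with $X$ form a family $Y\to T$, with the section $x_0$.

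**Lemma 6.2.** *Let $E$ be a connection on $X$. For a very general curve $C$ in this family, every subconnection of $E|_C$ extends to a subconnection of $E$.*

*Proof.* The projection $\epsilon:Y\to X$ is dominant. Its general fibre is irreducible, being open in a Grassmannian.

Let $E'$ be any connection on $X$. A subconnection of $\epsilon^*E'$ is constant along the general fibres of $\epsilon$. It therefore descends over a dense open subset of $X$, and so is the pullback of a subconnection of $E'$.

Applying this to $E'=\mathcal A(E)$ shows that $\epsilon^*\mathcal B(E)$ is generated by the identity. Lemma 2.1 then gives $\mathcal B(E)|_C=\mathcal B(E|_C)$. The claim follows from Lemma 2.2(3). ∎

*Proof of Theorem 1.1.* Suppose there are infinitely many pairwise non-isomorphic irreducible connections $M_i$, each a constituent of a connection $E_i$ as in the theorem. Choose a very general curve $C$ in the family with the following three properties.

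First, Lemma 6.2 holds for every $M_i\oplus M_j$. The $M_i|_C$ are then irreducible. They are pairwise non-isomorphic, since the graph of an isomorphism would extend to $X$.

Second, for each $i$, the curve meets an open set on which $E_i=M(P_i)$ with $P_i$ adapted and of Hodge type. Then $E_i|_C$ is of Hodge origin, by (L1) and Lemma 3.2.

Third, the closure of $C$ meets $D$ only at points to which the generic formal decompositions of all the $E_i$ extend (§A.3). The exponents of the $E_i|_C$ then lie in the finite set obtained by restricting $\Theta$.

This contradicts §6.3. ∎

**Corollary 6.3.** *Suppose that $X$, $\overline X$ and $\Theta$ are defined over $\overline{\mathbb Q}$. Then every constituent $M$ of an exponential Gauss–Manin connection on $X$ with exponents in $\Theta$ is defined over $\overline{\mathbb Q}$, even if $(Y,p,f)$ is not.*

*Proof.* By Theorem 1.1, $M$ has finitely many conjugates under $\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$. Write it as a generic member of a family $M_s$ over an irreducible $\overline{\mathbb Q}$-variety $S$.

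Among infinitely many independent generic points of $S$, two give isomorphic connections. Spreading out this isomorphism gives $M_s\cong M_{s'}$ for all $(s,s')$ in a dense open subset of $S\times S$ defined over $\overline{\mathbb Q}$. Now take $s'$ to be a general $\overline{\mathbb Q}$-point. ∎

## Appendix A. Results quoted from the literature

The general theory of holonomic modules is used freely, including the regular Riemann–Hilbert correspondence, base change, and the estimate for the characteristic variety of a proper direct image. The more specific inputs are as follows.

### A.1. Laplace transforms

See [KL85, §7] and [Ma91]. Let $N$ be adapted to $\Sigma$ over $X'$.

**(L1)** The direct image $\mathcal L(N)$ is concentrated in degree zero and is a connection. Its formation commutes with restriction to smooth subvarieties of $X'$. Its rank is the sum of the dimensions of the vanishing cycles of $N_x$ at the points of $\Sigma_x$. The exponents of $\mathcal L(N)|_{x\times\mathbb G_m}$ at $\tau=\infty$ are the $u\tau$ with $u\in\Sigma(N)_x$.

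**(L2)** The functor $\mathcal L$ is the restriction to $\tau\neq0$ of the Fourier transform, which renames $(t,\partial_t)$ as $(\partial_\tau,-\tau)$. It is exact and kills precisely the constant modules. It takes all other simple modules to irreducible connections.

**(L3)** Let $N_0$ be a regular holonomic module on $\mathbb A^1$ and put $\delta(x,t,t')=(x,t-t')$. Over a dense open subset of $X'$,
$$\mathrm{Hom}\big(\mathrm{pr}^*\mathcal L(N_0),\mathcal L(N)\big)\cong\mathcal L\big(H^0\delta_+(N\boxtimes\mathbb DN_0)\big).$$

### A.2. Exponents of direct images

Let $X$ be a curve, let $N$ be a module, and let $a\in\overline X$. The nonzero exponents of $\mathcal L(N)_\tau$ at $a$ are exactly the nonzero polar parts of the series $\tau u$, where $t=u(x)$ runs over the Puiseux branches of $\Sigma(N)$ above $a$. This is [Ro07, Theorem 1(2)], after rescaling $t$.

### A.3. The canonical lattice

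See [Ma96, §3]. Let $\mathscr M$ be a flat meromorphic connection on a complex manifold, with poles along a divisor $H$. Away from a closed analytic subset of codimension two in the manifold, the formal completion of $\mathscr M$ along $H$ decomposes, locally and after ramification, as $\bigoplus E^{q_i}\otimes R_i$ with each $R_i$ regular.

There is a coherent reflexive lattice $\Lambda\subset\mathscr M$ on the whole manifold with the following property. At the points just described, its completion is the Galois-invariant part of the sum of the Deligne lattices of the $R_i$. These are the logarithmic lattices whose residue eigenvalues have real part in $[0,1)$. On a surface $\Lambda$ is locally free.

### A.4. Nearby cycles and Hodge theory

For regular holonomic modules, the nearby cycles defined by the $V$-filtration correspond, with their monodromy, to the topological nearby cycles [Ka83].

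**(H1)** On a fixed smooth connected variety, only finitely many rational local systems of a given rank are direct factors of polarisable integral variations of Hodge structure [De87].

**(H2)** The local system of a polarisable rational variation is semisimple, and its endomorphism algebra carries a compatible Hodge structure of weight zero [De87, §1]. Central idempotents therefore have type $(0,0)$, and isotypic components are subvariations.

**(H3)** A polarisable variation on a dense open subset of a smooth variety extends whenever its local system extends [Gr70, Theorem 9.5].

**(H4)** The intersection complex of a polarisable variation underlies a pure Hodge module. Pure Hodge modules have semisimple underlying perverse sheaves, whose summands are generically direct factors of polarisable variations. Mixed Hodge modules are stable under the standard operations [Sai90].
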